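\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\PCC}{PCC}
\DeclareMathOperator{\SSup}{SS}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dimtot}{dimtot}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lm}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[subsubsection]{Definition}
\newtheorem{cnstr}[subsubsection]{Construction}
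\numberwithin{equation}{section}

\begin{document}

\title[Characteristic cycles via inseparable generating functions]{The image of the characteristic cycle map in positive characteristic via inseparable generating functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, after inverting $p$, the image of the characteristic cycle map of Beilinson and Saito on a smooth quasi-projective variety of characteristic $p$. It consists of all conical cycles of middle dimension in the cotangent bundle. On an affine variety we also prescribe the entire singular support, up to the zero section and conormal varieties of divisors. The sheaves are direct images of constant sheaves on explicit families of hypersurfaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$, let $X$ be a smooth connected variety of dimension $n\geq1$ over $k$, and let $\Lambda$ be a finite field of characteristic $\ell\neq p$.

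\subsubsection{The complex picture}
On a smooth complex variety, the characteristic cycles of constructible complexes are exactly the conical Lagrangian cycles (cf.\ \cite[Chapter IX]{KS}). Indeed, an irreducible Lagrangian cone is the conormal variety of a subvariety $B$. Up to sign, it differs from the characteristic cycle of the constant sheaf on $B$ by conormal varieties of smaller subvarieties, so one can argue by induction.

\subsubsection{The \'etale counterpart}
For $\cF\in D^b_c(X,\Lambda)$, Beilinson \cite{Bei} constructed the singular support $\SSup(\cF)\subset T^*X$, a closed conical subset of pure dimension $n$. Saito \cite{S1} attached multiplicities to its components. This gives a homomorphism
\[
\CC\colon K(X,\Lambda)\longrightarrow Z_n^{\mathrm{con}}(T^*X)
\]
from the Grothendieck group of $D^b_c(X,\Lambda)$ to the free abelian group on the irreducible closed conical subsets of dimension $n$.

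Because of wild ramification the components need not be Lagrangian, and the induction above breaks down. One would like to know what replaces the Lagrangian condition. Drinfeld asked which irreducible cones occur as components of singular supports \cite[\S1.3]{Bei}. Deligne proved that on a surface all of them do (see loc.\ cit.), by comparing an arbitrary non-conormal cone, \'etale locally at its generic point, with a list of explicit examples. His theorem is the closest earlier result to ours. In the other direction, the characteristic cycle of a given sheaf has been computed from its ramification in many cases (\cite{S1}, \cite{Y}).

\subsection{Statement of the result}

We treat the realization problem for whole cycles: which elements of $Z_n^{\mathrm{con}}(T^*X)$ are characteristic cycles? This asks for more than Drinfeld's question does. A sheaf built to contain one prescribed cone has further components, and one has to remove all of them without creating new ones. It turns out that, away from $p$, there is no obstruction, local or global.

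\begin{mainthm}\label{thmA}
If $X$ is quasi-projective, then
\[
\CC\colon K(X,\Lambda)[1/p]\longrightarrow Z_n^{\mathrm{con}}(T^*X)[1/p]
\]
is surjective. More precisely, for every $C\in Z_n^{\mathrm{con}}(T^*X)$ there are $c\geq0$ and $\cF\in D^b_c(X,\Lambda)$ with
\[
\CC(\cF)=p^c\,C,
\]
where $\cF$ is a finite direct sum of shifts of complexes $Rf_*\Lambda$ for projective morphisms $f\colon S\to X$.
\end{mainthm}

Thus the integral cokernel of $\CC$ is a $p$-primary torsion group. We do not determine this group.

\subsubsection{Singular supports}
In Theorem \ref{thmA} the unwanted components cancel against each other. On an affine variety one can avoid cancellation, at the price of some conormal components. For a subvariety $\Delta\subset X$, write $T^*_\Delta X$ for the closure of the conormal bundle of its smooth locus.

\begin{mainthm}\label{thmB}
Let $X$ be affine, and let $C\subset T^*X$ be any closed conical subset of pure dimension $n$. There are a projective morphism $f\colon S\to X$ with $S$ smooth and prime divisors $\Delta_1,\dots,\Delta_a\subset X$ such that
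\[
\SSup(Rf_*\Lambda)=C\cup T^*_XX\cup T^*_{\Delta_1}X\cup\dots\cup T^*_{\Delta_a}X.
\]
\end{mainthm}

Either theorem, applied to an affine open subset and followed by extension by zero, shows in particular that every irreducible cone of dimension $n$ occurs in Drinfeld's question.

\subsection{Motivation}

A classical way to produce a cone in $T^*X$ is a generating function (cf.\ \cite{H}). One takes a function $\Phi(x,y)$ that is homogeneous in auxiliary variables $y$, and records the covector $\partial\Phi/\partial x$ at the points where $\partial\Phi/\partial y=0$. In characteristic zero the outcome is always isotropic.

In characteristic $p$, take $X=\bA^n$, an integer $D\equiv1\pmod p$, and
\begin{equation}\label{model}
\Phi(x,z,w)=\sum_{j=1}^n x_jz_j^D+\sum_{j=1}^n w_j\,g_j(x,z)^p+\sum_{j=1}^n z_jw_j^p .
\end{equation}
The equations $\partial\Phi/\partial z_j=0$ only determine the $w_j$, by extraction of $p$-th roots. The equations $\partial\Phi/\partial w_j=0$ say that $g_j^p=0$, and the $g_j$ do not enter the covector $\sum z_j^D\,dx_j$. So the equations of the cone can be chosen without regard to the symplectic form. The prototype of this use of inseparability is the family of covers $(x,t)\mapsto(x^{p^i}+xt,t)$ in Deligne's theorem.

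\subsection{Outline of the argument}

Three things separate \eqref{model} from Theorem \ref{thmA}.

First, homogeneity of $\Phi$ bounds the degree of the $g_j$, while we need equations of unbounded degree. We lower the degree by adjoining $p$-power roots of monomials as new variables. This changes multiplicities only by powers of $p$, and realizes a large class of complete intersections.

Second, a cycle is rarely a complete intersection. However, the divisor of a rational function on a subvariety is a difference of two complete intersections whose residual parts coincide. The use of residual intersections in this way is classical in the theory of rational equivalence (cf.\ \cite{Sam}).

Third, when $X$ is not affine, the covector in the global version of \eqref{model} may be forced to vanish somewhere. The hypersurface $\Phi=0$ is then singular, and we lose control of the characteristic cycle. We confine this loss to a proper closed subset of the image in $X$ of the cycle being realized, and use induction on the dimension of that image.

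\subsection{Notation and conventions}

Subvarieties are closed and integral. Let $Y=P(T^*X)$ be the bundle of lines in $T^*X$, and let $Z_{n-1}(Y)$ be its group of $(n-1)$-cycles. Projectivization gives
\[
Z_n^{\mathrm{con}}(T^*X)=\bZ\,[T^*_XX]\oplus Z_{n-1}(Y).
\]
We denote by $\PCC(\cF)$ the second component of $\CC(\cF)$. For an $X$-scheme $W$ and an open subset $U\subset X$, we write $W_U$ for the preimage of $U$.

Our conventions on cycles follow \cite{F}. We use the following consequence of \cite[Lemma 1.7.2]{F} without comment. If $m$ sections of line bundles on an equidimensional Cohen--Macaulay scheme cut out a subscheme of codimension $m$, then raising one of them to the $q$-th power multiplies the fundamental cycle by $q$.

\subsection{Organization of the paper}

Section \ref{prelim} computes the characteristic cycle attached to a generating function. Section \ref{statement} formulates the realization theorem for complete intersections, and Section \ref{reductions} reduces Theorem \ref{thmA} to it. Section \ref{proof} constructs the generating function and finishes the proof. Appendix \ref{appendix} proves Theorem \ref{thmB}; it depends only on Section \ref{prelim}.

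\section{Preliminaries on characteristic cycles}\label{prelim}

\subsection{Recollections}\label{recollections}

We use the following results.

\begin{enumerate}
\item The singular support $\SSup(\cF)$ is closed, conical and of pure dimension $n$. Its image in $X$ is the support of $\cF$. If $S$ is smooth and $f\colon S\to X$ is proper, then
\[
\SSup(Rf_*\Lambda)\subset\{(f(y),\xi): y\in S,\ \xi\circ df_y=0\}.
\]
See \cite[Theorem 1.3, Lemmas 2.1--2.3]{Bei}.

\item The cycle $\CC(\cF)$ is an integral combination of the components of $\SSup(\cF)$. Let $u$ be a function defined near a closed point $x$, and suppose that the graph of $du$ meets $\SSup(\cF)$ at most over $x$. Then the total dimension of the vanishing cycles is given by
\[
-\dimtot\phi_x(\cF,u)=(\CC(\cF),du)_{T^*X,x}.
\]
See \cite[Theorems 5.9 and 5.18]{S1}.

\item The cycle $\CC(\cF)$ is additive in distinguished triangles and compatible with restriction to open subsets. For a smooth subvariety $B\subset X$ one has $\CC(\Lambda_B)=(-1)^{\dim B}[T^*_BX]$. See \cite[\S5.3]{S1}.

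\item If $y$ is an isolated critical point of a function $u$ on a smooth variety of dimension $s$, then
\[
-\dimtot\phi_y(\Lambda,u)=(-1)^s\mu_y,
\]
where $\mu_y$ is the length at $y$ of the zero scheme of $du$. This is Deligne's Milnor formula \cite{D}.
\end{enumerate}

\subsection{Direct images of constant sheaves}

The next statement is a case of Saito's push-forward formula (\cite{S2}, \cite{S3}). We include the proof, which follows the method of \cite{S2}, because we need it without projectivity assumptions on $X$.

\begin{prop}\label{push}
Let $f\colon S\to X$ be proper, with $S$ smooth of pure dimension $s$. Let $L$ be the tautological line bundle on $Y$, and let $\Sigma\subset S\times_XY$ be the zero scheme of the composite $L\to f^*\Omega^1_X\to\Omega^1_S$. Assume that $\dim\Sigma\leq n-1$. Then $\Sigma$ is empty or of pure dimension $n-1$, and
\[
\PCC(Rf_*\Lambda)=(-1)^s\pr_*[\Sigma],
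\]
where $\pr\colon\Sigma\to Y$ is the projection.
\end{prop}

\begin{proof}
The scheme $\Sigma$ is locally defined by $s$ equations in a smooth scheme of dimension $s+n-1$. Hence it is Cohen--Macaulay of pure dimension $n-1$, or empty. Let $C$ be the union of the zero section and the cone over $\pr(\Sigma)$. By \ref{recollections}(1), both sides of the formula are combinations of the $(n-1)$-dimensional components of $\pr(\Sigma)$.

Fix such a component, with cone $C_0$. Choose a closed point $(x,\xi)\in C_0$ with $\xi\neq0$, such that $[\xi]$ lies on no other component of $\pr(\Sigma)$ and has finite preimage in $\Sigma$. Let $t_1,\dots,t_n$ be \'etale coordinates on a neighborhood $U$ of $x$ whose only common zero is $x$, and write $\xi=\sum\xi_i\,dt_i$. For a matrix $(c_{ij})$ put
\[
u=\sum_it_i\Big(\xi_i+\sum_jc_{ij}t_j^p\Big),
\qquad\text{so that}\qquad
du=\sum_i\Big(\xi_i+\sum_jc_{ij}t_j^p\Big)dt_i .
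\]
The map $(U\setminus\{x\})\times\bA^{n^2}\to T^*X$ given by $du$ is smooth of relative dimension $n^2-n$. The preimage of $C$ therefore has dimension at most $n^2$, and its general fiber over $\bA^{n^2}$ is finite. Fix a general matrix and shrink $U$. Then the graph of $du$ meets $C$ only at $(x,\xi)$.

Let $\widehat\Sigma$ be the preimage of $\Sigma$ in $S\times_X(T^*X\setminus T^*_XX)$. The zero scheme of $d(u\circ f)$ is the fiber product of $\widehat\Sigma$ and the graph of $du$ over $T^*X$. It is finite and lies over $x$. Let $\mu$ be its length. Vanishing cycles commute with proper direct image, so \ref{recollections}(4) gives
\[
-\dimtot\phi_x(Rf_*\Lambda,u)=(-1)^s\mu .
\]
Since $\widehat\Sigma$ is Cohen--Macaulay of dimension $n$, the length $\mu$ is an intersection number \cite[Proposition 7.1]{F}. By the projection formula it equals $(\pr_*[\widehat\Sigma],du)_{T^*X,x}$. Compare this with \ref{recollections}(2) and divide by the positive number $(C_0,du)_{T^*X,x}$. We find that $C_0$ has the same coefficient on both sides.
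\end{proof}

\subsection{Generating functions}

Let $W\to X$ be a smooth projective morphism with $W$ connected. Let $\Phi$ be a section of a line bundle on $W$, with zero scheme $S$ and projection $f\colon S\to X$. The differential $d\Phi$ is well defined along $S$.

\begin{df}
The \emph{critical scheme} of $\Phi$ is the closed subscheme $\Gamma\subset S$ on which the relative differential $d_{W/X}\Phi$ vanishes.
\end{df}

On $\Gamma$ the differential $d\Phi$ takes values in the pullback of $\Omega^1_X$. If it is nowhere zero there, it defines a morphism $\kappa\colon\Gamma\to Y$.

\begin{cor}\label{hyp}
Assume that $d\Phi$ is nowhere zero on $\Gamma$ and that $\dim\Gamma\leq n-1$. Then $S$ is smooth, $\Gamma$ is empty or of pure dimension $n-1$, the projectivization of $\SSup(Rf_*\Lambda)$ lies in $\kappa(\Gamma)$, and
\[
\PCC(Rf_*\Lambda)=(-1)^{\dim S}\kappa_*[\Gamma].
\]
\end{cor}

\begin{proof}
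The differential $d\Phi$ is nowhere zero on $S$. So $S$ is a smooth divisor, and $d\Phi$ spans its conormal line bundle $N\subset\Omega^1_W|_S$. A point of $\Sigma$ with values in any scheme is a point of $S$ together with a line subbundle of $f^*\Omega^1_X\subset\Omega^1_W|_S$ that equals $N$. Such a subbundle is unique, and it exists exactly when $N$ maps to zero in $\Omega^1_{W/X}$. Hence $\Sigma\cong\Gamma$, with $\pr$ corresponding to $\kappa$. Apply Proposition \ref{push} and \ref{recollections}(1).
\end{proof}

\section{Statement of the result}\label{statement}

From now until the appendix, $X$ is a locally closed subvariety of $\bP^r$, with homogeneous coordinates $x_0,\dots,x_r$. Put $\cA=\cO_X(1)$ and $m=(r+1)^2$.

\subsection{A space of covectors}

\subsubsection{}\label{numbers}
Choose a power $e$ of $p$ with $e\geq m$, and define integers
\[
\beta=\frac{pe-1}{p-1},\qquad D=\frac{p^2e-1}{p-1},\qquad \delta=p^2D.
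\]
They satisfy
\begin{equation}\label{weights}
D=1+p\beta=\beta+pe .
\end{equation}
In particular $D\equiv1\pmod p$. Replacing $e$ by $pe$ replaces $D$ by $pD+1$, which is prime to $D$.

\begin{cnstr}\label{covectors}
Let $\sigma_1,\dots,\sigma_m\in H^0(X,\cA^\delta)$ be the monomials $x_ix_l^{\delta-1}$ with $0\leq i,l\leq r$. Since $p\mid\delta$, the transition functions of $\cA^\delta$ on the standard charts are $p$-th powers. So the $d\sigma_j$ are well-defined sections of $\Omega^1_X\otimes\cA^\delta$. They generate this bundle, because on the chart $x_l=1$ they include all the $dx_i$.

Let $P=\bP^{m-1}\times X$, with homogeneous coordinates $z_1,\dots,z_m$ on the first factor, and put
\[
\omega=\sum_{j=1}^m z_j^D\,d\sigma_j .
\]
Let $E\subset P$ be the zero locus of $\omega$. Then $\omega$ defines a morphism of $X$-schemes
\[
\pi\colon P\setminus E\longrightarrow Y .
\]
\end{cnstr}

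The set $E$ is the preimage, under the finite map $[z_j]\mapsto[z_j^D]$, of the projectivized kernel of $\cO_X^m\to\Omega^1_X\otimes\cA^\delta$. Hence
\begin{equation}\label{dims}
\dim P=n+m-1,\qquad \dim E=m-1 .
\end{equation}

\begin{df}
A \emph{form of level} $Q\geq1$ is a polynomial in $(z,x)$ that is bihomogeneous of bidegree $(Qe,\,Q(p^2e-1))$. Equivalently, it is a section of $\cL^Q$, where $\cL$ is the very ample line bundle $\cO(e,\,p^2e-1)$ on $\bP^{m-1}\times\bP^r$.
\end{df}

\subsection{Main result}

Let $\cI\subset Z_{n-1}(Y)[1/p]$ be the $\bZ[1/p]$-submodule spanned by the cycles $\PCC(Rf_*\Lambda)$ for all projective morphisms $f\colon S\to X$. Here $S$ is allowed to be singular. Since $\CC(\Lambda)=(-1)^n[T^*_XX]$ and a shift by one changes the sign of $\CC$, Theorem \ref{thmA} is equivalent to the following statement.

\begin{thm}\label{main}
We have $\cI=Z_{n-1}(Y)[1/p]$.
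\end{thm}

We deduce it from a realization theorem for complete intersections, valid for each choice of $e$ in \ref{numbers}.

\begin{thm}\label{ci}
Let $h_1,\dots,h_m$ be forms whose levels are powers of $p$. Let $U\subset X$ be a nonempty open subset, and let $Z\subset P_U$ be the zero scheme of $h_1,\dots,h_m$. Assume that $\dim Z\leq n-1$ and $Z\cap E=\emptyset$. Then there are a projective morphism $f\colon S\to X$ and an integer $c$ such that
\[
\PCC(Rf_*\Lambda)|_{Y_U}=\pm p^c\,\pi_*[Z].
\]
\end{thm}

Note that $\pi|_Z\colon Z\to Y_U$ is proper, because $Z$ is proper over $U$.

\section{Reductions}\label{reductions}

In this section we assume Theorem \ref{ci} and deduce Theorem \ref{main}.

\subsection{Reduction to principal cycles}

\begin{prop}\label{principal}
Let $V\subset Y$ be a subvariety of dimension $n$ with image $B\subset X$, and let $\varphi\in k(V)^\times$. There is an element of $\cI$ that differs from $\dv(\varphi)$ by a cycle supported over a proper closed subset of $B$.
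\end{prop}

We postpone the proof to the next subsection.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\cZ_i\subset Z_{n-1}(Y)[1/p]$ be spanned by the subvarieties whose image in $X$ has dimension at most $i$. Then $\cZ_{-1}=0$, and $\cZ_{n-1}$ is the whole module. We show by induction that $\cZ_i\subset\cI$.

Let $Z\subset Y$ be a subvariety of dimension $n-1$ whose image $B$ has dimension $i$, and let $\eta$ be the generic point of $B$. The fiber $Z_\eta$ is a subvariety of dimension $n-1-i$ of $Y_\eta\cong\bP^{n-1}_{k(B)}$. The cycle $\gamma=(-1)^i\PCC(\Lambda_B)$ lies in $\cI$ and is supported over $B$. By \ref{recollections}(3), applied away from the singular locus of $B$, its fiber $\gamma_\eta$ is a linear subspace of dimension $n-1-i$.

The class of this subspace generates $\mathrm{CH}_{n-1-i}(Y_\eta)$. So there are an integer $a$, subvarieties $V_{\alpha,\eta}\subset Y_\eta$ of dimension $n-i$, and nonzero rational functions $\varphi_\alpha$ on them, with
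\[
[Z_\eta]=a\gamma_\eta+\sum_\alpha\dv(\varphi_\alpha).
\]
The closure $V_\alpha$ of $V_{\alpha,\eta}$ in $Y$ has dimension $n$ and image $B$. The cycle
\[
[Z]-a\gamma-\sum_\alpha\dv_{V_\alpha}(\varphi_\alpha)
\]
is supported over $B$ and has no component dominating $B$, so it lies in $\cZ_{i-1}$. By Proposition \ref{principal}, each $\dv_{V_\alpha}(\varphi_\alpha)$ lies in $\cI+\cZ_{i-1}$. Thus $[Z]\in\cI+\cZ_{i-1}=\cI$.
\end{proof}

\subsection{Reduction to complete intersections}

We now prove Proposition \ref{principal}. Fix $e$ as in \ref{numbers}.

\subsubsection{Lifting $V$}\label{lifting}
After renumbering, $d\sigma_1,\dots,d\sigma_n$ form a basis of $\Omega^1_X\otimes\cA^\delta$ on an open neighborhood $U_0\subset X$ of the generic point of $B$. This basis identifies $Y_{U_0}$ with $\bP^{n-1}\times U_0$. The closed subscheme
\[
\{z_{n+1}=\dots=z_m=0\}\subset P_{U_0}
\]
misses $E$, and on it $\pi$ is the finite surjective map
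\[
[z_1:\dots:z_n]\longmapsto[z_1^D:\dots:z_n^D].
\]
Choose a point of this subscheme over the generic point of $V$, and let $\widetilde V$ be its closure in $P$. Put $B'=B\setminus U_0$ and $U=X\setminus B'$. Then $B'$ is a proper closed subset of $B$, and $\widetilde V_U=\widetilde V_{U_0}$ misses $E$.

The extension $k(\widetilde V)/k(V)$ is generated by $D$-th roots of $n-1$ elements, and $p\nmid D$. By Kummer theory its degree $\nu$ divides $D^{n-1}$. Write $\widetilde\varphi$ for the pullback of $\varphi$ to $\widetilde V$. By \cite[Proposition 1.4]{F},
\begin{equation}\label{norm}
\pi_*\dv(\widetilde\varphi)=\nu\dv(\varphi)\qquad\text{over }U .
\end{equation}

\subsubsection{A complete intersection containing $\widetilde V$}
For all large $Q$, the forms of level $Q$ vanishing on $\widetilde V$ generate the ideal sheaf of $\widetilde V$ in $P$, twisted by $\cL^Q$. Take such a level which is a power of $p$, and let $h_1,\dots,h_{m-1}$ be general forms of that level vanishing on $\widetilde V$. Let $\cV\subset P$ be their zero scheme.

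The linear system has no base points outside $\widetilde V$. The local ring of $P$ at the generic point of $\widetilde V$ is regular of dimension $m-1$, so the general forms $h_j$ generate its maximal ideal. In view of \eqref{dims}, we obtain the following.
\begin{itemize}
\item The scheme $\cV$ is a local complete intersection of pure dimension $n$.
\item The variety $\widetilde V$ is a component of $\cV$ of multiplicity one.
\item The set $F=(\cV\cap E)\setminus\widetilde V$ is finite.
\end{itemize}
Let $R$ be the reduced union of the other components of $\cV$. It contains $F$.

\subsubsection{The last equation}
Write $\widetilde\varphi=A'/A''$, where $A'$ and $A''$ are forms of the same level. Choose a form $G$ that vanishes on $R$ but not identically on $\widetilde V$. Multiplying $G$ by a form not identically zero on $\widetilde V$, we may assume that the level $Q$ of $GA'$ is an arbitrarily large power of $p$. Choose a form $G_0$ of level $Q$ that vanishes on $\widetilde V$, but at no point of $F$ and at no generic point of $R$. Put
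\[
h'=GA'+G_0,\qquad h''=GA''+G_0 .
\]
Then $h'/h''=\widetilde\varphi$ on $\widetilde V$, and $h'=h''=G_0$ on $R$. Neither form vanishes at a generic point of $\cV$ or at a point of $F$.

Let $Z'$ and $Z''$ be the zero schemes of $h'$ and $h''$ on $\cV$. Since $\cV$ is Cohen--Macaulay, they are effective Cartier divisors on it. By \cite[Lemma 1.7.2]{F} their cycles can be computed component by component. The contributions of $R$ agree, and therefore
\begin{equation}\label{difference}
[Z']-[Z'']=\dv(\widetilde\varphi).
\end{equation}

\subsubsection{}
Both $Z'_U$ and $Z''_U$ miss $E$, because $\widetilde V_U$ misses $E$ and neither $h'$ nor $h''$ vanishes on $F$. Theorem \ref{ci} applies to each of them. Together with \eqref{norm} and \eqref{difference}, it yields an element of $\cI$ that equals $\nu\dv(\varphi)$ over $X\setminus B'$.

Now repeat the construction with $pe$ in place of $e$. We get an element of $\cI$ that equals $\nu_1\dv(\varphi)$ away from another proper closed subset of $B$, where $\nu_1$ divides $(pD+1)^{n-1}$. The integers $\nu$ and $\nu_1$ are coprime, so a suitable integral combination of the two elements proves Proposition \ref{principal}. \qed

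\section{Proof of the main theorem}\label{proof}

It remains to prove Theorem \ref{ci}. Replacing each $h_j$ by a suitable power whose exponent is a power of $p$, we may assume that all the $h_j$ have the same level $Q$. This multiplies $[Z]$ by a power of $p$.

\subsection{Lowering the degree}

Give $z_j$ bidegree $(1,0)$ and $x_i$ bidegree $(0,1)$. A \emph{fractional monomial} is a monomial in $(z,x)$ with exponents in $\frac1Q\bZ_{\geq0}$. Its \emph{height} is the least $i\geq0$ such that its $p^i$-th power is an ordinary monomial. Let $\cT$ be the finite set of fractional monomials of bidegree $(1,p^2)$.

We use the following observation twice. A fractional monomial of bidegree $(a,p^2a)$, with $a$ a positive integer, and of height at most $i$, is a product of $a$ elements of $\cT$ of height at most $i$. To see this, split its $p^i$-th power into $a$ ordinary monomials of equal bidegree.

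\begin{cnstr}\label{tower}
For each $\mu\in\cT$ introduce a variable $v_\mu$ of bidegree $(1,p^2)$, and define polynomials $\rho_\mu$ and $g_\mu$ as follows.
\begin{itemize}
\item If $\mu$ has height $0$, put $\rho_\mu=v_\mu-\mu$ and $g_\mu=\rho_\mu^{\,e}$.
\item Otherwise write $\mu^p=\mu_1\cdots\mu_p$, with $\mu_1,\dots,\mu_p\in\cT$ of smaller height. Put $\rho_\mu=v_\mu^p-v_{\mu_1}\cdots v_{\mu_p}$ and $g_\mu=\rho_\mu^{\,e/p}$.
\end{itemize}
\end{cnstr}

The polynomial $g_\mu$ has bidegree $(e,p^2e)$. It is monic of degree $e$ in $v_\mu$, and the other variables $v_{\mu'}$ occurring in it have smaller height. By induction on the height,
\begin{equation}\label{roots}
v_\mu^Q\equiv\mu^Q\pmod{(\rho_{\mu'})_{\mu'\in\cT}} .
\end{equation}

\begin{lm}\label{lower}
For $1\leq j\leq m$ there is a polynomial $g_j\in k[z,x,v]$ of bidegree $(e,p^2e-1)$ with $g_j^Q\equiv h_j$ modulo $(\rho_\mu)_{\mu\in\cT}$.
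\end{lm}

\begin{proof}
Write $h_j=\sum c_MM$ as a combination of monomials. Each $M^{1/Q}$ is a fractional monomial of bidegree $(e,p^2e-1)$. As $e\geq m$, some $z_i$ occurs in it with exponent at least $1$. The integer parts of the exponents of $x_0,\dots,x_r$ add up to at least
\[
p^2e-1-(r+1)\geq p^2-1 .
\]
So $M^{1/Q}$ is divisible by an ordinary monomial $M'$ of bidegree $(1,p^2-1)$. The quotient has bidegree $(e-1,\,p^2(e-1))$, and is therefore a product $\mu_1\cdots\mu_{e-1}$ of elements of $\cT$. Put
\[
g_j=\sum_M c_M^{1/Q}\,M'\,v_{\mu_1}\cdots v_{\mu_{e-1}} .
\]
The claim follows from \eqref{roots}, since $Q$ is a power of $p$.
\end{proof}

\subsubsection{}
Let $I=\{1,\dots,m\}\sqcup\cT$. Denote the variables $z_j$ and $v_\mu$ together by $y_i$, $i\in I$. Thus $y_i$ has bidegree $(1,a_i)$, with $a_j=0$ and $a_\mu=p^2$. We have one polynomial $g_i$ for each $i\in I$. Put $b_i=(\delta-a_i)/p$. Then
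\begin{equation}\label{bideg}
g_i\text{ has bidegree }\Big(e,\ \frac{\delta-b_i}{p}\Big)\qquad\text{for all }i\in I .
\end{equation}
Indeed, $(\delta-b_i)/p=(p-1)D+a_i/p^2=p^2e-1+a_i/p^2$.

Let $P'\to X$ be the projective bundle with homogeneous coordinates $y_i\in H^0(P',\cO_{P'}(1)\otimes\cA^{a_i})$. Write $\cO(a,b)=\cO_{P'}(a)\otimes\cA^b$. A polynomial of bidegree $(a,b)$ defines a section of $\cO(a,b)$. Consider the closed subschemes
\[
T=\{g_\mu^p=0\ \text{for all }\mu\in\cT\},\qquad
Z_1=\{g_i^p=0\ \text{for all }i\in I\}
\]
of $P'_U$.

\begin{lm}\label{cycle}
Forgetting the variables $v_\mu$ defines a finite morphism $\tau\colon T\to P_U$. As sets, $Z_1=\tau^{-1}(Z)$. Moreover $\tau_*[Z_1]=p^{c_1}[Z]$ for some integer $c_1$.
\end{lm}

\begin{proof}
If all the $z_j$ vanished at a point of $T$, so would all the $v_\mu$, by \eqref{roots}. Hence $\tau$ is defined everywhere. The equations of $T$ form a triangular system of monic equations in the $v_\mu$. So $\tau$ is finite and flat of degree $(pe)^{|\cT|}$, and $T$ is Cohen--Macaulay of pure dimension $n+m-1$.

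The $\rho_\mu$ are nilpotent on $T$. By Lemma \ref{lower}, there is a power $q\geq p$ of $p$ with $g_j^{Qq}=\tau^*h_j^q$ on $T$ for $1\leq j\leq m$. This gives the statement about sets, and shows that $Z_1$ has codimension $m$ in $T$ if it is nonempty. Computing the cycle of the zero scheme of these $m$ sections in two ways gives
\[
(Qq/p)^m[Z_1]=q^m\tau^*[Z].
\]
It remains to apply $\tau_*$ and to use $\tau_*\tau^*=(pe)^{|\cT|}$.
\end{proof}

\subsection{The generating function}

\begin{cnstr}
Let $W\to P'$ be the projective bundle with homogeneous coordinates
\[
t\in H^0(W,\cO_W(1)),\qquad
w_i\in H^0\big(W,\cO_W(1)\otimes\cO(\beta,b_i)\big)\quad(i\in I).
\]
Put
\[
\Phi=t^p\sum_{j=1}^m\sigma_jz_j^D+t^{p-1}\sum_{i\in I}w_i\,g_i^p+\sum_{i\in I}y_i\,w_i^p .
\]
By \eqref{weights} and \eqref{bideg}, every term is a section of $\cO_W(p)\otimes\cO(D,\delta)$. Let $S\subset W$ be the zero scheme of $\Phi$, and let $f\colon S\to X$ be the projection. This is a projective morphism, defined over all of $X$.
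\end{cnstr}

Let $\Gamma\subset W_U$ be the critical scheme of $\Phi$ over $U$.

\begin{lm}\label{critical}
The projection $W\to P'$ induces a finite flat morphism $\Gamma\to Z_1$ of degree $p^{|I|}$. The section $t$ is invertible on $\Gamma$, and $d\Phi=t^p\omega$ there.
\end{lm}

\begin{proof}
We work on a chart $x_l=1$, $y_{i_0}=1$. At a point with $t=0$ we have
\[
\Phi=\sum_i y_iw_i^p,\qquad \frac{\partial\Phi}{\partial y_i}=w_i^p\quad(i\neq i_0).
\]
If these all vanished, then all the $w_i$ would vanish together with $t$, which is impossible. Hence $\Gamma$ lies in the chart $t=1$.

With $t=1$, the polynomial $\Phi$ is homogeneous of degree $D$ when the $y_i$ have weight $1$ and the $w_i$ have weight $\beta$. Since $D\equiv1\pmod p$, Euler's identity reads
\[
\Phi=\sum_iy_i\frac{\partial\Phi}{\partial y_i}+\beta\sum_iw_i\frac{\partial\Phi}{\partial w_i}.
\]
So on the chart $y_{i_0}=1$ we may replace the generator $\Phi$ of the ideal of $\Gamma$ by $\partial\Phi/\partial y_{i_0}$. That ideal is therefore generated by
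\[
\frac{\partial\Phi}{\partial w_i}=g_i^p,\qquad
\frac{\partial\Phi}{\partial z_j}=w_j^p+\sigma_jz_j^{D-1},\qquad
\frac{\partial\Phi}{\partial v_\mu}=w_\mu^p ,
\]
for $i\in I$, $1\leq j\leq m$ and $\mu\in\cT$. The first group of equations defines $Z_1$. The others adjoin one $p$-th root for each $i\in I$. This proves the first assertion.

Finally, the differentials of the $g_i^p$ are zero. So the part of $d\Phi$ in the direction of $X$ is $\sum z_j^D\,d\sigma_j=\omega$, and the remaining part vanishes on $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ci}]
By Lemmas \ref{cycle} and \ref{critical}, the morphism $\Gamma\to P_U$ is finite, has image $Z$, and pushes $[\Gamma]$ forward to $p^{c_1+|I|}[Z]$. In particular $\dim\Gamma\leq n-1$. Since $Z$ misses $E$, the differential $d\Phi=t^p\omega$ is nowhere zero on $\Gamma$, and $\kappa$ is the composite of $\Gamma\to P_U\setminus E$ with $\pi$. Corollary \ref{hyp}, applied over $U$, gives
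\[
\PCC(Rf_*\Lambda)|_{Y_U}=\pm\kappa_*[\Gamma]=\pm p^{c_1+|I|}\,\pi_*[Z].
\qedhere
\]
\end{proof}

This completes the proof of Theorem \ref{main}, and hence of Theorem \ref{thmA}.

\appendix

\section{Singular supports on affine varieties}\label{appendix}

We prove Theorem \ref{thmB}. The method is to prescribe the first jet of a generating function along an inseparable cover of the projectivization of $C$, and to choose the rest of the function generically. The notation is independent of Sections \ref{statement}--\ref{proof}.

\subsection{An inseparable cover with equations of low degree}

Let $x_1,\dots,x_m$ generate the $k$-algebra $\cO(X)$. Since $X$ is affine, the surjection $\cO_X^m\to\Omega^1_X$, $\xi\mapsto\sum\xi_j\,dx_j$, has a section. This section embeds $Y$ in $\bP^{m-1}\times X$, in such a way that a point $([\xi],x)$ of $Y$ is the line spanned by the nonzero covector $\sum\xi_j\,dx_j$.

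Let $Z\subset Y$ be the projectivization of $C$. It is the zero set of finitely many forms $h_\alpha\in\cO(X)[\xi_1,\dots,\xi_m]$ of some common degree $e\geq1$. Choose
\[
Q=p^b\geq2\max(e,p)+2 .
\]
Let $J\subset\cO(X)$ be a finite set containing the $x_j$ and the coefficients of the $h_\alpha$. Introduce variables $z_j$ and $v_{c,j,i}$, for $c\in J$, $1\leq j\leq m$ and $1\leq i\leq b$, and the equations
\begin{equation}\label{affinetower}
v_{c,j,1}^p=c\,z_j^p,\qquad v_{c,j,i+1}^p=v_{c,j,i}\,z_j^{p-1}\quad(1\leq i<b).
\end{equation}
On $k$-points these say that $v_{c,j,i}=c^{1/p^i}z_j$. On their zero set, $h_\alpha(z_1^Q,\dots,z_m^Q)$ is therefore the $Q$-th power of a form $g_\alpha$ of degree $e$ in the $z_j$ and $v_{c,j,b}$. Add the equations $g_\alpha=0$ to \eqref{affinetower}. If the number of variables is even, add one more variable together with the equation that it vanishes.

We obtain an odd number $N\geq3$ of variables, and a closed subset $\widetilde Z\subset W=\bP^{N-1}\times X$ cut out by forms of degree at most $\max(e,p)$. Setting $\xi_j=z_j^Q$ gives a finite bijective map $\widetilde Z\to Z$.

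\subsection{A general generating function}

Put
\[
\Phi_0=\sum_{j=1}^m\big(x_jz_j^p-v_{x_j,j,1}^p\big)z_j^{Q-p}.
\]
This form of degree $Q$ vanishes on $\widetilde Z$, and $d\Phi_0=\sum z_j^Q\,dx_j$.

Let $H$ be the vector space spanned by the products $g^2MM'$, where $g$ is one of the forms defining $\widetilde Z$, $M$ is a monomial of degree $Q-2\deg g\geq2$ in the $N$ variables, and $M'\in\{1,x_1,\dots,x_m\}$. The elements of $H$ have zero first jet at the points of $\widetilde Z$. At a closed point outside $\widetilde Z$, the space $H$ surjects onto the first jets on $W$, and also onto the second jets along the fiber $\bP^{N-1}$.

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $\Phi$ be a general element of $\Phi_0+H$, with zero scheme $S$ and critical scheme $\Gamma$. The variety $W$ has dimension $n+N-1$. At a given point outside $\widetilde Z$, the following conditions on $\Phi$ have the indicated codimension:
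\begin{itemize}
\item the first jet vanishes: codimension $n+N$;
\item the point lies in $\Gamma$: codimension $N$;
\item the point lies in $\Gamma$ and the Hessian along the fiber is degenerate: codimension $N+1$.
\end{itemize}
The last count is valid for $p=2$ as well, because $N-1$ is even. Hence, outside $\widetilde Z$, the differential $d\Phi$ is nowhere zero on $S$, the scheme $\Gamma$ has dimension at most $n-1$, and the locus in $\Gamma$ with degenerate Hessian has dimension at most $n-2$.

Along $\widetilde Z$, the first jets of $\Phi$ and $\Phi_0$ agree. So $\widetilde Z\subset\Gamma$, the differential $d\Phi$ is nowhere zero on $\widetilde Z$, and $\kappa$ restricts to the bijection $\widetilde Z\to Z$.

Corollary \ref{hyp} now applies. The components of $\Gamma$ all have dimension $n-1$. They are the components of $\widetilde Z$, together with others on which the Hessian is generically nondegenerate.

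Consider a point of $\Gamma$ with nondegenerate Hessian, and dehomogenize $\Phi$ near it. The partial derivatives along the fiber cut out a subscheme $X'$ that is \'etale over $X$ near this point. On $X'$ the function $\Phi$ has nonzero differential, its zero scheme is $\Gamma$, and $\kappa$ is given by that differential. So each component of the second kind maps, generically finitely, onto the projectivization of $T^*_\Delta X$ for a prime divisor $\Delta\subset X$.

Thus every component of $\Gamma$ contributes positively to $\kappa_*[\Gamma]$. By Corollary \ref{hyp}, the projectivization of $\SSup(Rf_*\Lambda)$ is exactly $\kappa(\Gamma)$. Finally, $f\colon S\to X$ is surjective, so the singular support contains the zero section by \ref{recollections}(1).
\end{proof}

\end{document}
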